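\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{\rm Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\id}{id}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\Gamma}

\title[Non-orderability of diffeomorphism groups]{Non-orderability of the Hamiltonian group and the diffeomorphism group of a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $G$ be the Hamiltonian diffeomorphism group of a closed symplectic manifold, or the identity component of the diffeomorphism group of a closed manifold of dimension at least two.
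  We prove that every finite subset of $G$ lies in a finitely generated subgroup which has no non-trivial action on the line or the circle.
  Consequently, for a closed surface of genus at least two, these torsion-free groups are neither left-orderable nor circularly orderable.
  The proof also applies to volume-preserving and contact diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Thurston74a}, Thurston proved that a non-trivial finitely generated group of germs of $C^1$-diffeomorphisms tangent to the identity surjects onto $\ZZ$.
This theorem is a source of orders on diffeomorphism groups.
Recall that a group is \textit{left-orderable} (resp.\ \textit{circularly orderable}) if it has a total order (resp.\ a circular order) invariant under left multiplication.
Using Thurston's theorem, Calegari \cite{Calegari04} and Calegari and Rolfsen \cite{CR15} obtained such orders on groups of diffeomorphisms which fix a submanifold of small codimension pointwise.
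In particular, the compactly supported diffeomorphisms of a connected non-compact manifold form a left-orderable group.

On a closed manifold there is no fixed point at which Thurston's theorem could be applied, and often there is no torsion to obstruct an order either.
For example, let $\Sigma$ be a closed oriented surface of genus at least two.
The identity component $\Diff_0(\Sigma)$ of its diffeomorphism group is torsion-free, and so is the Hamiltonian diffeomorphism group $\Ham(\Sigma,\omega)$.
To our knowledge, it has been an open problem whether these groups are left-orderable.

Two known results are close to this problem.
Hyde \cite{Hyde19} proved that the group of homeomorphisms of the disk fixing the boundary is not left-orderable, which settles the topological version.
His group cannot be transplanted smoothly into a disk in $\Sigma$, since the diffeomorphisms supported in a disk form a left-orderable group.
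Following work of Mann \cite{Mann15} and Militon \cite{Militon16}, Chen and Mann \cite{CM23} proved that, in dimension at least two, the identity component of the group of compactly supported diffeomorphisms has no non-trivial action on a one-manifold.
This does not decide orderability, since the group is uncountable.
Indeed, their theorem applies to $\RR^2$, where the group is left-orderable and each of its countable subgroups acts faithfully on the line.

We solve the problem for all closed manifolds and all four classical geometries.
Let $M$ be a closed connected manifold of dimension $n \geq 2$, and let $G$ be one of the following groups of $C^\infty$-diffeomorphisms:
\begin{itemize}
  \item[(D)] the identity component $\Diff_0(M)$;
  \item[(S)] the group $\Ham(M,\omega)$, where $\omega$ is a symplectic form;
  \item[(V)] the group of exact (that is, zero flux) diffeomorphisms preserving a volume form $\Omega$, where $n \geq 3$;
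  \item[(C)] the identity component of the contactomorphism group of a co-oriented contact structure.
\end{itemize}
Our main result is the following:

\begin{theorem}\label{main_theorem}
  Every finite subset of $G$ is contained in a finitely generated perfect subgroup $\GG \subset G$ such that all homomorphisms
  \[
    \GG \to \Homeo(\RR) \quad \text{and} \quad \GG \to \Homeo(S^1)
  \]
  are trivial.
\end{theorem}

Thus compactness is the only thing that decides orderability.

\begin{corollary}\label{cor:dichotomy}
  The group $G$ is neither left-orderable nor circularly orderable.
  For a connected manifold without boundary of dimension at least two, the compactly supported version of each of the groups (D), (S), (V), and (C) is left-orderable if and only if the manifold is non-compact.
\end{corollary}

The first assertion passes to every group containing $G$, such as the symplectomorphism group or the group of $C^r$-diffeomorphisms.

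A central extension of a non-orderable group can be left-orderable, as the universal covering of $\Diff_0(S^1)$ shows.
This does not happen for $G$.

\begin{corollary}\label{cor:central}
  No central extension of $G$ is left-orderable.
  In particular, the universal covering group of $G$ is not left-orderable.
\end{corollary}

The proof of Theorem \ref{main_theorem} uses a substitute for an element of order two.
Near each point of $M$, we construct a diffeomorphism $t$ which displaces a small ball $V$ and whose square is isotopic to the identity away from $V$.
In case (S), this requires the symplectic action of $t^2$ on $V$ and its Calabi invariant to vanish.
We then generate a group by diffeomorphisms with small supports.
Given an action on the line, we take the generator $s$ which moves a base point farthest, and a ball $V$ as above containing its support.
The generators commuting with $s$ have a common fixed point.
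This point is fixed by $t^2$, hence by $t$, and this forces the remaining generators to fix it.

Some ingredients are borrowed.
Comparing commuting elements in an ordered group goes back at least to Witte \cite{Witte94}, and the combination of such comparisons with relations of the form $twt^{-1} = w^{-1}$ is Hyde's idea \cite{Hyde19} (see also \cite{Triestino20}).
The commutator identities in Lemma \ref{lem:identities} are instances of the displacement trick (see \cite{BIP08}), and the use of commuting subgroups with disjoint supports follows \cite{Mann15}, \cite{Militon16}, and \cite{CM23}.

The paper is arranged as follows.
Section \ref{sec:preliminaries} collects facts on diffeomorphism groups and on actions on one-manifolds.
Section \ref{sec:half_turn} constructs the diffeomorphism $t$, and Section \ref{sec:subgroup} the subgroup $\GG$.
Theorem \ref{main_theorem} is proved in Section \ref{sec:fixed_point}, and the corollaries in Section \ref{sec:orders}.
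Section \ref{sec:example} lists cases in which $G$ is torsion-free.

\section{Preliminaries}\label{sec:preliminaries}

We write $[a,b] = aba^{-1}b^{-1}$, and we fix a Riemannian metric on $M$.

\subsection{Fragmentation and perfectness}

A chart of $M$ is \textit{standard} if it identifies the given structure with the one defined on $\RR^n$ by
\[
  \sum_i dx_{2i-1} \wedge dx_{2i}, \qquad
  dx_1 \wedge \dots \wedge dx_n, \qquad
  dx_n + \sum_i (x_{2i-1}dx_{2i} - x_{2i}dx_{2i-1})
\]
in cases (S), (V), and (C), respectively.
In case (D) every chart is standard.
Each point of $M$ is the origin of a standard chart.
By a \textit{ball} we mean an open round ball in a standard chart.

Let $U \subset M$ be open.
We call a vector field $\xi$ with compact support in $U$ \textit{admissible on $U$} under the following condition:
\begin{itemize}
  \item[(D)] no condition;
  \item[(S)] $\xi$ has a Hamiltonian function with compact support in $U$;
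  \item[(V)] the form $\iota_\xi \Omega$ is closed and represents zero in $H_c^{n-1}(U;\RR)$;
  \item[(C)] $\xi$ is a contact vector field.
\end{itemize}
Let $\widehat{G}(U)$ be the group of time-one maps of compactly supported isotopies of $U$ generated by time-dependent admissible vector fields.
Thus $\widehat{G}(M) = G$.
By cutting off vector fields or their potentials, one sees that all orbits of $\widehat{G}(U)$ in $U$ are open.
Hence $\widehat{G}(U)$ acts transitively on $U$ if $U$ is connected.

In case (S), if $U$ is contained in a ball, the Calabi homomorphism
\[
  \Cal \colon \widehat{G}(U) \to \RR, \qquad \Cal(f) = \int_0^1 \!\! \int_U H_\theta \, \omega^{n/2} \, d\theta
\]
is well defined, where $H_\theta$ is a compactly supported Hamiltonian generating $f$.
It is surjective for non-empty $U$ and compatible with inclusions.
For such $U$ we set
\[
  G(U) =
  \begin{cases}
    \ker (\Cal) & \text{in case (S),} \\
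    \widehat{G}(U) & \text{in the other cases.}
  \end{cases}
\]
We also set $G(M) = G$.

The next theorem is due to Thurston in cases (D) and (V), to Banyaga in case (S), and to Rybicki in case (C).

\begin{theorem}[\cite{Thurston74b}, \cite{Banyaga78}, {\cite[Chapters 2, 4, and 5]{Banyaga97}}, \cite{Rybicki10}]\label{thm:classical}
  The following hold.
  \begin{enumerate}
    \item The group $G$ is simple, and $G(D)$ is perfect for every ball $D$.
    \item If a connected open set $U \subset M$ is the union of a family of balls, then $\widehat{G}(U)$ is generated by the groups $\widehat{G}(D)$ with $D$ in this family.
  \end{enumerate}
\end{theorem}

We need the following standard form of the second statement, in which the factors lie in perfect groups.

\begin{lemma}\label{lem:fragmentation}
  Let $U$ be either $M$ or a connected open subset of a ball, and let $\varepsilon > 0$.
  Then $G(U)$ is generated by the groups $G(D)$, where $D \subset U$ is a ball of diameter less than $\varepsilon$.
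\end{lemma}

\begin{proof}
  Only case (S) requires an argument.
  Assume first that $U$ is contained in a ball, and let $f \in G(U)$.
  By Theorem \ref{thm:classical} (2), we can write $f = f_1 \cdots f_k$ with $f_j \in \widehat{G}(D_j)$, where the $D_j \subset U$ are balls of diameter less than $\varepsilon$.
  Since $U$ is connected, we may insert trivial factors and assume that $D_j \cap D_{j+1} \neq \emptyset$.
  For $0 < j < k$, choose $e_j \in \widehat{G}(D_j \cap D_{j+1})$ with $\Cal(e_j) = \Cal(f_1 \cdots f_j)$, and set $e_0 = e_k = \id$.
  Then
  \[
    f = (e_0 f_1 e_1^{-1}) (e_1 f_2 e_2^{-1}) \cdots (e_{k-1} f_k e_k^{-1}).
  \]
  Since $\Cal(f) = 0$, the $j$-th factor lies in $G(D_j)$ for every $j$.

  Next let $U = M$.
  The groups $G(B)$, where $B$ runs over all balls, generate a non-trivial normal subgroup of $G$.
  This subgroup is $G$ by simplicity, and we apply the first case to each $B$.
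\end{proof}

\subsection{Actions on the line and the circle}

In this subsection, $X$ is $\RR$ or $S^1$, and all actions on $X$ are by orientation-preserving homeomorphisms.
We use the following classical facts.

\begin{theorem}[see \cite{Ghys01}, {\cite[Chapter 2]{Navas11}}, \cite{Calegari04}]\label{thm:one_dim}
  The following hold.
  \begin{enumerate}
    \item Let a finitely generated group act on $X$ without a global fixed point.
    Then either there is a closed discrete orbit, or there is a unique minimal non-empty closed invariant set $K$.
    In the latter case, collapsing the closure of each component of $X \setminus K$ to a point gives a minimal action on a space $X'$ homeomorphic to $X$.
    \item (H\"older) A group acting freely on $X$ is abelian.
    If $Z$ acts freely on $\RR$, then there are an injective homomorphism $\tau \colon Z \to \RR$ and a non-decreasing map $f \colon \RR \to \RR$ with $f(zx) = f(x) + \tau(z)$.
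    \item A countable left-orderable group acts faithfully on $\RR$, and a countable circularly orderable group acts faithfully on $S^1$.
  \end{enumerate}
\end{theorem}

If $X = \RR$ and there is no global fixed point, then every non-empty invariant set is unbounded in both directions.
In particular, a closed discrete orbit is then order-isomorphic to $\ZZ$.
For both choices of $X$, the action on a closed discrete orbit factors through a cyclic group.

\begin{lemma}\label{lem:commuting_conjugate}
  Let a group $\Lambda$ act on $X$, and let $A \subset \Lambda$ be a finitely generated subgroup which commutes elementwise with $A' = gAg^{-1}$ for some $g \in \Lambda$.
  Then $\Fix([A,A])$ is non-empty.
  If $X = \RR$, it is unbounded above.
\end{lemma}

\begin{proof}
  We may assume that $\Fix(A)$ is empty if $X = S^1$, and bounded above if $X = \RR$.
  In the second case, both $A$ and $A'$ preserve the interval $(\sup \Fix(A), \infty)$, where $\sup \emptyset = -\infty$.
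  Let $Y$ denote this interval if $X = \RR$, and the circle otherwise.
  We apply Theorem \ref{thm:one_dim} (1) to the action of $A$ on $Y$.

  If $A$ has a closed discrete orbit in $Y$, then $[A,A]$ fixes this orbit pointwise, and we are done.
  Otherwise, the unique minimal set $K$ is preserved by $A'$, and $A'$ acts on the collapsed space $Y'$.
  The fixed set in $Y'$ of an element of $A'$ is closed and $A$-invariant, so it is empty or all of $Y'$.
  By H\"older's theorem, $[A',A']$ acts trivially on $Y'$.
  It therefore fixes $K$ pointwise, since the fibers of $Y \to Y'$ are points or closed intervals which meet $K$ only in their endpoints.
  Hence $[A,A]$ fixes $g^{-1}(K)$ pointwise, which proves the lemma.
\end{proof}

To treat the line and the circle together, let $\pi \colon \RR \to X$ be the universal covering.
If $\gamma \in \Homeo_+(X)$ has a fixed point, we denote by $\widetilde{\gamma}$ its unique lift to $\RR$ which has a fixed point.
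Then $\gamma$ fixes $\pi(y)$ if and only if $\widetilde{\gamma}$ fixes $y$.
By uniqueness, if $\beta$ and $\gamma$ have fixed points, we have
\begin{equation}\label{eq:lifts}
  \widetilde{\gamma^k} = \widetilde{\gamma}^{\,k} \quad (k \in \ZZ), \qquad
  \widetilde{\beta \gamma \beta^{-1}} = \widetilde{\beta} \, \widetilde{\gamma} \, \widetilde{\beta}^{-1}.
\end{equation}
In particular, $\widetilde{\beta}$ and $\widetilde{\gamma}$ commute if $\beta$ and $\gamma$ do.

\begin{lemma}\label{lem:inversion}
  Let $t, w \in \Homeo_+(X)$ each have a fixed point, and assume that $twt^{-1} = w^{-1}$.
  Then every fixed point of $t^2$ is fixed by $w$.
\end{lemma}

\begin{proof}
  Let $\pi(y)$ be fixed by $t^2$.
  Then $\widetilde{t}^{\,2}(y) = y$, and hence $\widetilde{t}(y) = y$ because $\widetilde{t}$ is increasing.
  Suppose that $\widetilde{w}(y) \neq y$.
  Replacing $w$ with $w^{-1}$ if necessary, we may assume that $\widetilde{w}(y) > y$, so that $\widetilde{w}^{-1}(y) < y$.
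  But (\ref{eq:lifts}) gives
  \[
    \widetilde{w}^{-1}(y) = \widetilde{t}\bigl(\widetilde{w}(y)\bigr) > \widetilde{t}(y) = y,
  \]
  which is a contradiction.
\end{proof}

\section{Half-turns}\label{sec:half_turn}

\subsection{The construction}

The square of a cut-off rotation by the angle $\pi$ is the identity near the center, but the obvious isotopy rotates the central ball once.
We cancel this rotation by a second, smaller twist.
In case (S), the same twist cancels the value of the Hamiltonian on the central ball, that is, the symplectic action.

\begin{proposition}\label{prop:half_turn}
  For every $p \in M$, there exist concentric balls $V \subset B \subset B'$ of distinct radii centered at $p$, and elements $t \in G(B)$ and $g, h \in G$, such that:
  \begin{enumerate}
    \item $t(V) \cap V = \emptyset$;
    \item $t^2 \in G(B \setminus \overline{V})$;
    \item $h$ is supported in $B' \setminus V$, and $ht(V) \cap B = \emptyset$;
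    \item $g(B') \cap B' = \emptyset$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Take a standard chart centered at $p$, and let $B_a$ be the ball of radius $a$ about the origin.
  Choose $g \in G$ with $g(p) \neq p$, and then $r > 0$ so small that $B' = B_{3r}$ satisfies (4).
  We set $B = B_{2r}$.

  Let $R_\theta$ be the rotation by the angle $\theta$ in the $(x_1,x_2)$-plane, and let $\xi$ be its generating vector field.
  The rotation preserves the standard structure and each ball $B_a$.
  For $0 < a < b \leq 2r$, there is a vector field $\xi_{a,b}$ which is admissible on $B_b$ and equal to $\xi$ on $B_a$.
  In cases (D) and (V), we multiply $\xi$ by a radial cut-off function.
  The result is divergence-free, and $H_c^{n-1}(B_b;\RR) = 0$.
  In cases (S) and (C), we multiply the Hamiltonian of $\xi$, which is a constant multiple of $x_1^2 + x_2^2$, by a function compactly supported in $B_b$ and equal to $1$ on $B_a$.
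  In case (S), we allow this function to take negative values, and we choose it so that the product has integral zero.
  In all cases the flow of $\xi_{a,b}$ lies in $G(B_b)$ and agrees with $R_\theta$ on $B_a$.

  Let $\varphi^\theta$ be the flow of $\xi_{r,2r}$.
  Choose $q \in B_r$ with $R_\pi(q) \neq q$ and $T \in \widehat{G}(B_r)$ with $T(q) = p$.
  We set
  \[
    \sigma = T \varphi^\pi T^{-1} \in G(B).
  \]
  Then $\sigma$ preserves $B_r$, and $\sigma(p) \neq p$.
  Since $\varphi^{2\pi}$ is the identity on $B_r$, it commutes with $T$, and so
  \[
    \sigma^2 = \varphi^{2\pi}.
  \]
  As $n \geq 2$, the set $B' \setminus \{p\}$ is connected.
  Hence there is $h \in \widehat{G}(B' \setminus \{p\})$ with $h\sigma(p) \notin \overline{B}$.
  Take $\delta \in (0, r/3)$ so small that $B_{3\delta}$ is disjoint from $\sigma(B_{3\delta})$ and from the support of $h$, and that $h\sigma(B_{3\delta}) \cap B = \emptyset$.
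  Let $\psi^\theta$ be the flow of $\xi_{2\delta,3\delta}$, and set
  \[
    V = B_\delta, \qquad k = \psi^{-2\pi}, \qquad t = \sigma k \in G(B).
  \]
  Since $k$ is the identity on $B_{2\delta}$, the maps $t$ and $\sigma$ agree on $V$.
  This gives (1) and (3).

  It remains to prove (2).
  The element $\sigma^{-1} k \sigma$ lies in $G(\sigma^{-1}(B_{3\delta}))$, and $\sigma^{-1}(B_{3\delta}) \subset B \setminus B_{3\delta}$.
  Hence this element commutes with $k$ and lies in $G(B \setminus \overline{V})$.
  We obtain
  \[
    t^2 = \sigma^2 (\sigma^{-1} k \sigma) k = (\varphi^{2\pi} \psi^{-2\pi}) (\sigma^{-1} k \sigma).
  \]
  The first factor is the endpoint of the isotopy $\varphi^\theta \psi^{-\theta}$, $0 \leq \theta \leq 2\pi$.
  This isotopy preserves the structure and is the identity on $B_{2\delta}$, so it has compact support in $B \setminus \overline{V}$.
  This proves (2) in cases (D) and (C).
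  It also proves (2) in case (V), because for $n \geq 3$ we have
  \[
    H_c^{n-1}(B \setminus \overline{V};\RR) \cong H_1(B \setminus \overline{V};\RR) = 0.
  \]
  In case (S), let $H$ and $H'$ be the chosen Hamiltonians of $\varphi^\theta$ and $\psi^\theta$.
  The isotopy is generated by
  \[
    H - H' \circ \varphi^{-\theta}.
  \]
  On $B_{2\delta}$, the functions $H$ and $H'$ are equal and $R_\theta$-invariant, so this Hamiltonian vanishes there.
  Thus it has compact support in $B \setminus \overline{V}$.
  Its integral is zero, and (2) follows.
\end{proof}

\subsection{Commutators with a half-turn}

Let $V$, $B$, $t$, and $h$ be as in Proposition \ref{prop:half_turn}.
For $u \in G$ supported in $V$, we set
\[
  w(u) = [u,t].
\]
This element is supported in $B$.

\begin{lemma}\label{lem:identities}
  For $u, v \in G$ supported in $V$, we have
  \begin{align}
    t \, w(u) \, t^{-1} &= w(u)^{-1}, \label{eq:inverted} \\
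    [u,v] &= w(u) \, w(v) \, w(u^{-1}v^{-1}), \label{eq:commutator} \\
    w(u) &= [h \, w(u) \, h^{-1}, t]. \label{eq:perfect}
  \end{align}
\end{lemma}

\begin{proof}
  Write $\bar{u} = tut^{-1}$, so that $w(u) = u \bar{u}^{-1}$.
  By Proposition \ref{prop:half_turn} (1), barred elements commute with unbarred ones.
  By (2), the element $t^2$ commutes with $u$, that is, $t \bar{u} t^{-1} = u$.
  Therefore $t w(u) t^{-1} = \bar{u} u^{-1} = w(u)^{-1}$.
  Next, we have
  \[
    w(u) \, w(v) \, w(u^{-1}v^{-1}) = (u v u^{-1} v^{-1}) (\bar{u}^{-1} \bar{v}^{-1} \bar{v} \bar{u}) = [u,v].
  \]
  Finally, (3) shows that $h w(u) h^{-1} = uc$, where $c = h \bar{u}^{-1} h^{-1}$ is supported outside $B$.
  Since $c$ commutes with $t$, we get $[uc,t] = [u,t]$.
\end{proof}

\section{The finitely generated subgroup}\label{sec:subgroup}

Let $F \subset G$ be a finite set.
We construct the subgroup $\GG$ in three steps, each of which depends only on the preceding ones.

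\textit{Step 1.}
By compactness, we can choose finitely many sets of data
\[
  (V_i, B_i, B_i', t_i, g_i, h_i), \qquad 1 \leq i \leq N,
\]
as in Proposition \ref{prop:half_turn} such that the balls $V_i$ cover $M$.
Take $\varepsilon > 0$ such that every subset of $M$ of diameter at most $3\varepsilon$ is contained in some $V_i$.
Since $G(B_i)$ is perfect, there is a finite set $C_i \subset G(B_i)$ such that $t_i$ is a product of commutators of elements of $C_i$.

\textit{Step 2.}
We call an element of $G$ \textit{small} if it lies in $G(D)$ for a ball $D$ of diameter less than $\varepsilon$.
We apply Lemma \ref{lem:fragmentation} to $M$ and to the connected sets $B_i \setminus \overline{V_i}$.
This gives a finite set $S = S^{-1}$ of small elements with the following properties:
\begin{itemize}
  \item[(a)] the group $\langle S \rangle$ contains $F$ and all $C_i$, $g_i$, and $h_i$;
  \item[(b)] each $t_i^2$ is a product of elements of $S$ supported in $M \setminus \overline{V_i}$.
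\end{itemize}
For each $s \in S$, we fix a ball $D_s$ of diameter less than $\varepsilon$ with $s \in G(D_s)$.
We also fix an expression of $s$ as a product of commutators of elements of $G(D_s)$.

\textit{Step 3.}
Let $W_i$ be the finite set consisting of the elements
\[
  [u,t_i], \qquad [v,t_i], \qquad [u^{-1}v^{-1},t_i],
\]
where $[u,v]$ runs over the commutators in the fixed expressions of those $s \in S$ for which $D_s \subset V_i$.
We set
\[
  \GG = \langle S \cup W_1 \cup \dots \cup W_N \rangle, \qquad
  A_i = \langle W_i \cup C_i \cup \{h_i\} \rangle.
\]
By (a), the group $\GG$ contains $F$, the elements $g_i$ and $t_i$, and the subgroups $A_i$.
Note that the entries $u$ and $v$ themselves are not taken as generators.

\begin{lemma}\label{lem:properties}
  The following hold.
  \begin{enumerate}
    \item If $s \in S$ and $D_s \subset V_i$, then $s \in \langle W_i \rangle$.
    \item The element $t_i$ and the set $W_i$ are contained in $[A_i,A_i]$.
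    \item The groups $A_i$ and $g_i A_i g_i^{-1}$ commute elementwise.
    \item The group $\GG$ is perfect.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Assertion (1) follows from (\ref{eq:commutator}).
  We have $t_i \in [A_i,A_i]$ by the choice of $C_i$, and then $W_i \subset [A_i,A_i]$ by (\ref{eq:perfect}).
  This proves (2).
  Every element of $A_i$ is supported in $B_i'$, and $g_i$ displaces $B_i'$, which gives (3).
  Each ball $D_s$ is contained in some $V_i$, so (1) shows that the sets $W_i$ generate $\GG$.
  Hence (4) follows from (2).
\end{proof}

\section{Global fixed points}\label{sec:fixed_point}

The main step toward Theorem \ref{main_theorem} is the following.

\begin{proposition}\label{prop:fixed_point}
  Every action of $\GG$ by homeomorphisms on $X = \RR$ or $S^1$ has a global fixed point.
\end{proposition}

\begin{proof}
  The action preserves the orientation since $\GG$ is perfect.
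  We denote an element of $\GG$ and its image in $\Homeo_+(X)$ by the same letter.
  By Lemma \ref{lem:properties} (1) and (2), each element of $S$, each element of $W_i$, and each $t_i$ lies in one of the groups $[A_j,A_j]$.
  By Lemmas \ref{lem:properties} (3) and \ref{lem:commuting_conjugate}, such an element $\gamma$ has a fixed point in $X$, and the fixed set of the lift $\widetilde{\gamma}$ is unbounded above.
  (For $X = S^1$, the latter holds by periodicity.)
  In particular, Lemma \ref{lem:inversion} and (\ref{eq:inverted}) give
  \begin{equation}\label{eq:fix_inclusion}
    \Fix(t_i^2) \subset \Fix(\langle W_i \rangle) \qquad (1 \leq i \leq N).
  \end{equation}
  Since $t_i^2 \in \langle S \rangle$ for all $i$, it suffices to find a point fixed by every element of $S$.

  Take $x \in \RR$.
  If $\widetilde{s}(x) = x$ for all $s \in S$, then $\pi(x)$ is such a point.
  Otherwise, choose $s \in S$ for which $\widetilde{s}(x)$ is largest.
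  As $S = S^{-1}$, we have $\widetilde{s}(x) > x$.
  Since $\widetilde{s}$ has a fixed point greater than $x$, the increasing sequence $\widetilde{s}^{\,k}(x)$ has a finite limit $y$.
  We shall show that every element of $S$ fixes $\pi(y)$.

  First, let $s' \in S$ commute with $s$.
  Then the lifts commute, and the choice of $s$ implies that
  \[
    \widetilde{s'}\bigl(\widetilde{s}^{\,k}(x)\bigr) = \widetilde{s}^{\,k}\bigl(\widetilde{s'}(x)\bigr) \leq \widetilde{s}^{\,k+1}(x) < y
  \]
  for all $k \geq 0$.
  In the limit we get $\widetilde{s'}(y) \leq y$.
  The same holds for the inverse of $s'$, which also belongs to $S$.
  Thus $s'$ fixes $\pi(y)$.

  The union of all balls $D_{s'}$ ($s' \in S$) which meet $D_s$ has diameter at most $3\varepsilon$.
  Choose $i$ such that this union is contained in $V_i$.
  In particular, $s$ is supported in $V_i$.
  By (b), the element $t_i^2$ is a product of elements of $S$ commuting with $s$, so it fixes $\pi(y)$.
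  By (\ref{eq:fix_inclusion}), the group $\langle W_i \rangle$ fixes $\pi(y)$ as well.

  Now let $s' \in S$ be arbitrary.
  If $D_{s'}$ is disjoint from $D_s$, then $s'$ commutes with $s$.
  If not, then $D_{s'} \subset V_i$, and $s' \in \langle W_i \rangle$ by Lemma \ref{lem:properties} (1).
  In either case $s'$ fixes $\pi(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
  The group $\GG$ of Section \ref{sec:subgroup} is finitely generated and perfect, and it contains the given finite set $F$.
  Suppose that it acts non-trivially on $X = \RR$ or $S^1$.
  By Proposition \ref{prop:fixed_point}, the set $\Fix(\GG)$ is a non-empty proper closed subset of $X$.
  Let $J$ be a component of its complement.
  Then $J$ is homeomorphic to $\RR$, and it is $\GG$-invariant since the action preserves the orientation.
  The action on $J$ has no global fixed point, which contradicts Proposition \ref{prop:fixed_point}.
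\end{proof}

\begin{remark}
  Since each element of $G$ lies in such a subgroup $\GG$, the group $G$ itself has no non-trivial action on the line or the circle.
  For closed manifolds in case (D), this recovers the result of Chen and Mann \cite{CM23} mentioned in the introduction.
\end{remark}

\section{Orders and central extensions}\label{sec:orders}

Throughout this section, $\GG \subset G$ is a non-trivial subgroup as in Theorem \ref{main_theorem}.

\begin{proof}[Proof of Corollary \ref{cor:dichotomy}]
  A left order or a circular order on $G$ restricts to one on $\GG$.
  By Theorem \ref{thm:one_dim} (3), the group $\GG$ would act faithfully on $\RR$ or $S^1$, contrary to Theorem \ref{main_theorem}.

  The non-compact case is known (see \cite{CR15}), and we recall the argument.
  Let $\Lambda$ be a non-trivial finitely generated group of compactly supported diffeomorphisms of a connected non-compact manifold.
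  The interior of $\Fix(\Lambda)$ is non-empty and proper, so it has a frontier point $p$.
  Every element of $\Lambda$ fixes $p$ with derivative equal to the identity, and the group of germs of $\Lambda$ at $p$ is non-trivial.
  By Thurston's theorem \cite{Thurston74a}, $\Lambda$ surjects onto $\ZZ$.
  A group whose non-trivial finitely generated subgroups all surject onto $\ZZ$ is left-orderable \cite{BH72}, and this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:central}]
  Let $1 \to Z \to E \to G \to 1$ be a central extension.
  Let $\GG_E \subset E$ be the preimage of $\GG$, and set $\Lambda = [\GG_E,\GG_E]$.
  Since $\GG$ is perfect, $\Lambda$ surjects onto $\GG$.
  Lift a finite generating set of $\GG$ to $\Lambda$, and let $L$ be the subgroup generated by the lifts.
  Then $\GG_E = LZ$, and hence
  \[
    \Lambda = [L,L] \subset L \subset \Lambda.
  \]
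  Thus $\Lambda$ is finitely generated, perfect, and non-trivial.

  Suppose that $E$ is left-orderable.
  Then $\Lambda$ acts faithfully on $\RR$.
  By restricting to a component of the complement of $\Fix(\Lambda)$, we obtain an action on $\RR$ without a global fixed point.
  It has no closed discrete orbit, since $\Lambda$ does not surject onto $\ZZ$.
  By Theorem \ref{thm:one_dim} (1), we get a minimal action of $\Lambda$ on $\RR$.
  Let $Z_0$ be the image of $Z \cap \Lambda$ in $\Homeo_+(\RR)$.
  The fixed set of an element of $Z_0$ is closed and $\Lambda$-invariant, so $Z_0$ acts freely.

  If $Z_0$ is trivial or infinite cyclic, then $\GG$ acts minimally on $\RR/Z_0$, which is a line or a circle.
  This contradicts Theorem \ref{main_theorem}.

  Otherwise, let $\tau \colon Z_0 \to \RR$ and $f$ be as in Theorem \ref{thm:one_dim} (2).
  The image of $\tau$ is dense.
  We claim that every non-decreasing map $f'$ with $f'(zx) = f'(x) + \tau(z)$ differs from $f$ by a constant.
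  Indeed, if $f(x') - f(x) < \tau(z)$, then $x' < zx$, and so $f'(x') - f'(x) \leq \tau(z)$.
  By density we obtain $f'(x') - f'(x) \leq f(x') - f(x)$, and the claim follows by symmetry.
  Applying the claim to $f' = f \circ \lambda$, we obtain a homomorphism
  \[
    \Lambda \to \RR, \qquad \lambda \mapsto f \circ \lambda - f.
  \]
  On $Z \cap \Lambda$ it is given by $\tau$, so it is non-trivial.
  This contradicts the perfectness of $\Lambda$.
\end{proof}

\section{Examples}\label{sec:example}

When $G$ has torsion, it is not left-orderable for a trivial reason.
We record some cases where this reason is absent.

Let $M$ be a closed aspherical manifold whose fundamental group has trivial center, for instance a closed hyperbolic manifold.
By a theorem of Borel (see \cite{ConnerRaymond72}), a finite group acting faithfully on $M$ injects into $\mathrm{Out}(\pi_1(M))$.
Hence $\Diff_0(M)$ is torsion-free.
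Similarly, $\Ham(M,\omega)$ is torsion-free if $\pi_2(M) = 0$, by a theorem of Polterovich \cite{Polterovich02}.
This includes the standard symplectic tori.
Together with Theorem \ref{main_theorem} and Corollary \ref{cor:dichotomy}, we obtain the following:

\begin{corollary}
  Let $\Sigma$ be a closed oriented surface of positive genus with an area form $\omega$.
  Then $\Ham(\Sigma,\omega)$ contains an infinite, finitely generated, torsion-free group which has no non-trivial action on the line or the circle.
  In particular, $\Ham(\Sigma,\omega)$ and $\Diff_0(\Sigma)$ are not left-orderable, although for every point $p \in \Sigma$ their subgroups of elements compactly supported in $\Sigma \setminus \{p\}$ are left-orderable.
\end{corollary}

\end{document}
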